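# The quaternionic Calabi problem: counterexamples, a sharp threshold, and nilmanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every quaternionic dimension $n\ge2$ we give compact HKT manifolds on which the quaternionic Monge–Ampère equation has no smooth solution for some smooth positive density. This disproves the quaternionic Calabi conjecture for general compact HKT manifolds. On the Hopf manifold with weights $(1,a,\dots,a)$, $a\ge 1$, the equation is solvable for all data if and only if $a\le 2+\frac1{n-1}$. We also prove the original conjecture of Alesker and Verbitsky, which assumes a trivial canonical bundle, whenever all eigenvalues of the Obata holonomy have modulus one. This includes all HKT nilmanifolds.

## 1. Introduction

For concave elliptic equations in the eigenvalues of the complex Hessian on a closed Hermitian manifold, a $\mathcal C$-subsolution implies a $C^{2,\alpha}$ estimate. This is due to Székelyhidi [Sz] and, under optimal structure conditions, to Yuan [Y], who notes that his method also covers real Hessian equations. For equations of Monge–Ampère type every admissible function is a subsolution, and existence follows as in Yau's theorem. Whether the same holds over the quaternions has been open.

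Let $(M,I,J,K)$ be a compact connected hypercomplex manifold of real dimension $4n$. A hyperhermitian metric is *HKT* if its $(2,0)$-form $\Omega$ satisfies $\partial\Omega=0$. Given $f\in C^\infty(M)$, the *quaternionic Calabi problem* asks for $\varphi\in C^\infty(M)$ and $A>0$ with
$$(\Omega+\partial\partial_J\varphi)^n=Ae^f\,\Omega^n,\qquad \Omega+\partial\partial_J\varphi>0. \tag{1}$$

Alesker and Verbitsky conjectured solvability when the canonical bundle is holomorphically trivial, or equivalently when the holonomy of the Obata connection lies in $SL(n,\mathbb H)$ [AV2, Conjecture 1.5]. The conjecture was later stated for all compact HKT manifolds [AS1, §1.2], [AS2]. The best previous results are the following.

* The $C^0$ estimate holds in general (Alesker–Shelukhin [AS2], Sroka [Sr]).
* Equation (1) is solvable if $M$ has a compatible metric that is flat hyperkähler (Alesker [A]), hyperkähler (Dinew–Sroka [DS]), or locally conformally hyperkähler (Gentili–Vezzoni [GV2]). The last class contains the Hopf manifolds with equal weights.
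* On locally flat HKT manifolds with trivial canonical bundle there is a continuous weak solution (Gentili–Trusiani–Vezzoni [GTV]).
* On certain 8-dimensional nilmanifolds there is a smooth solution for torus-invariant $f$ (Gentili–Vezzoni [GV1]).

Both forms of the conjecture are recorded as open in the 2026 papers [GTV, GV2].

Fix $n\ge2$, $\lambda>1$ and real weights $1=a_1\le a_2\le\dots\le a_n$. Put $|a|=\sum a_j$ and
$$\delta_t(q_1,\dots,q_n)=(t^{a_1}q_1,\dots,t^{a_n}q_n),\qquad M_a=(\mathbb H^n\setminus\{0\})/\langle\delta_\lambda\rangle .$$
The Hopf manifold $M_a\cong S^1\times S^{4n-1}$ is hypercomplex and carries HKT metrics (Lemma 1).

**Theorem A.** *If $|a|>2n$, some smooth positive volume form on $M_a$ is not the Riemannian volume form of any HKT metric. In particular, for every HKT metric on $M_a$ there is a smooth $f$ for which (1) has no solution $(\varphi,A)$.*

**Theorem B.** *If $\sum_j\max(a_j-2,0)\le1$, then (1) is solvable on $M_a$ for every HKT metric and every smooth $f$.*

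**Corollary.** *For the weights $(1,a,\dots,a)$, equation (1) is solvable for all $f$ if and only if $a\le2+\frac1{n-1}$.*

For example, the quaternionic Calabi–Yau theorem holds on $\mathbb H^2\setminus\{0\}$ modulo $(q_1,q_2)\sim(2q_1,8q_2)$. It fails modulo $(q_1,q_2)\sim(2q_1,9q_2)$.

The failure comes from expansion by the holonomy $\delta_\lambda$. Without exponential expansion it cannot occur.

**Theorem C.** *Let $M$ be a compact connected HKT manifold. Suppose that all eigenvalues of all elements of its Obata holonomy group have modulus one. Then (1) is solvable for every smooth $f$. In particular, this holds for every HKT metric on a nilmanifold with a left-invariant hypercomplex structure.*

**What remains open.** The holonomy of $M_a$ is not contained in $SL(n,\mathbb H)$. Theorem A therefore refutes the general conjecture but not the original one. The hypothesis of Theorem C forces holonomy in $SL(n,\mathbb H)$, so that theorem proves the original conjecture for a class containing all hyperkähler manifolds and all HKT nilmanifolds. We do not settle it outside this class. Theorems A and B are complementary if $n=2$ or $a_2\ge2$, but leave some other weights undecided.

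**Methods.** The complex theory in [Sz, Y] rests on a Liouville theorem. On $\mathbb H=\mathbb R^4$ there are nonconstant negative subharmonic functions. We build a barrier from one of them and slide it along the flow $\delta_t$ to obtain Theorem A.

Theorem B uses a maximum principle in doubled variables. Its last step is a reflection coupling in the spirit of Ishii–Lions [IL]. Theorem C extends a differential inequality of [A, DS, GV2] to the Obata connection of an arbitrary hypercomplex manifold.

## 2. Conventions and known facts

Tangent spaces are right $\mathbb H$-modules, and $\xi$ always runs over $1,\mathbf i,\mathbf j,\mathbf k$. A real symmetric form is *hyperhermitian* if it is invariant under the unit quaternions. Traces and determinants are real. Eigenvalues of hyperhermitian forms come in groups of four, and we write $\operatorname{Det}=\det^{1/4}$.

Let $\nabla$ be the Obata connection, the torsion-free connection preserving $I,J,K$. On $\mathbb H^n$ it is the usual flat connection. Put
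$$\mathcal Hu(v,v')=\tfrac14\sum_\xi\nabla^2u(v\xi,v'\xi).$$
Up to a constant factor, which we absorb in $\varphi$, the form $\partial\partial_Ju$ is the $(2,0)$-form of $\mathcal Hu$. A hyperhermitian metric is HKT exactly when it is locally of the form $\mathcal Hu$ [BS, AV1]. So (1) reads
$$G:=g+\mathcal H\varphi>0,\qquad \operatorname{Det}G=Ae^f\operatorname{Det}g. \tag{2}$$
Write
$$Lu=\operatorname{tr}_G\nabla^2u=\operatorname{tr}_G\mathcal Hu,\qquad \mathcal T=\operatorname{tr}_Gg,\qquad\text{so that}\quad L\varphi=4n-\mathcal T .$$

We use three known facts.

* **(K1)** By the maximum principle, $e^{-\max f}\le A\le e^{-\min f}$, and two solutions with the same right-hand side differ by a constant.
* **(K2)** $\operatorname{osc}\varphi\le C_0$, where $C_0$ depends only on the HKT structure and $\|f\|_{C^0}$ [AS2, Sr].
* **(K3)** If all smooth solutions with data $tf$, $0\le t\le1$, satisfy $G\le Cg$ with one constant $C$, then (2) is solvable. This is the continuity method with the Evans–Krylov theorem in the form of [TWWY]; see [GV2, §§1 and 3].

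In the existence proofs, $c$ and $C$ denote positive constants depending only on the manifold, $g$ and $\|f\|_{C^2}$. There we normalize $0\le\varphi\le C_0$. Equation (2) and (K1) give
$$\mathcal T\ge c,\qquad\text{and at any point}\quad \mathcal T\le C\ \Longrightarrow\ G\le C'g. \tag{3}$$

## 3. HKT metrics on Hopf manifolds

Define a smooth function $\Phi$ on $\mathbb H^n\setminus\{0\}$ by
$$\sum_j|q_j|^2e^{-2a_j\Phi}=1 .$$
Then $\Phi\circ\delta_t=\Phi+\log t$, and $\{\Phi=0\}$ is the unit sphere. Also $\Phi\ge\log|q_1|$, with equality on the first axis.

**Lemma 1.** *The form $g=\mathcal H\Phi$ is a $\delta_t$-invariant HKT metric. For every hyperhermitian metric $G$,*
$$|d\Phi|_G^2\le\tfrac12\operatorname{tr}_Gg. \tag{4}$$

*Proof.* Invariance is clear, so let $|q|=1$. Let $P\in\mathbb H$ be the gradient at $0$ of $\zeta\mapsto\Phi(q+v\zeta)$. The Laplacian of this function at $0$ is $4g(v,v)$. Put $S=\sum a_j|q_j|^2\ge1$. Taking the gradient and Laplacian of the defining equation gives
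$$SP=\sum_j\bar v_jq_j,\qquad 4S\,g(v,v)=2|v|^2+2\sum_j|v_j-a_jq_j\bar P|^2 .$$
Hence $g>0$. Since $S|P|\le|v|$, we also get $\sum_\xi d\Phi(v\xi)^2=|P|^2\le2g(v,v)$. Summing over a quaternionic $G$-orthonormal basis gives (4). ∎

For equal weights, (4) appears in [GV2]. Until §6, $g$ denotes the metric of Lemma 1.

**Lemma 2.** *Every HKT metric on $M_a$ has the form $c(g+\mathcal H\varphi)$ with $c>0$ and $\varphi\in C^\infty(M_a)$.*

*Proof.* Lift the metric to a form $G'$ on $\mathbb H^n\setminus\{0\}$. Say that a distribution $u$ has degree $d$ if $u\circ\delta_\lambda=\lambda^du$. Let $e_1,\dots,e_n$ be the standard basis. For $v\in e_j\mathbb H$ and $v'\in e_k\mathbb H$, the function $G'(v,v')$ has degree $-a_j-a_k>-4|a|$. It is therefore locally integrable and tempered on $\mathbb H^n$.

Away from $0$, local potentials give
$$\Delta_{q_l}G'=4\mathcal H\big(G'(e_l,e_l)\big).$$
The $(v,v')$ component of the difference of the two sides is supported at $0$ and has degree $-a_j-a_k-2a_l>-4|a|$. Derivatives of the Dirac mass have degree at most $-4|a|$, so this difference vanishes. Summing over $l$ gives $\Delta G'=\mathcal H(\operatorname{tr}G')$ on $\mathbb H^n$.

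Choose a tempered solution $V$ of $\Delta V=\operatorname{tr}G'$. It is smooth away from $0$. The form $G'-\mathcal HV$ is harmonic and tempered, hence polynomial. Near a nonzero point it has a smooth potential, and a Taylor polynomial of that potential of high degree is then a global potential. Adding this polynomial to $V$, we obtain $G'=\mathcal HV$.

Now $\mathcal H(V\circ\delta_\lambda-V)=0$, so $V\circ\delta_\lambda-V$ is a harmonic polynomial. Write it as $c\log\lambda+\sum_{d>0}P_d$, where $P_d$ has degree $d$. Each $P_d$ satisfies $\mathcal HP_d=0$. The function
$$u=V-c\Phi-\sum_{d>0}\frac{P_d}{\lambda^d-1}$$
descends to $M_a$, and $G'=cg+\mathcal Hu$. At a maximum of $u$ we see that $c>0$. ∎

It therefore suffices to study (2) with the background metric $g$. On the cover we write $U=\Phi+\varphi$, so that $G=\mathcal HU$. Determinants on the cover are taken in Euclidean coordinates.

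## 4. Proof of Theorem A

Write $q=(x,y)\in\mathbb H\times\mathbb H^{n-1}$. Call a function *symmetric* if it is invariant under left multiplication of each of $q_2,\dots,q_n$ by unit quaternions. These maps preserve the hypercomplex structure and $\Phi$.

### 4.1. A subharmonic function

Since $|a|>2n$, we have $a_n>2$. Choose $0<\sigma<2<m<m'$, all so close to $2$ that
$$m'+2+(n-1)\frac{(\sigma+2)m'}{\sigma}\le2|a|,\qquad m+\frac{2m}\sigma<2a_n. \tag{5}$$
This is possible because the left-hand sides tend to $4n$ and $4$.

For $x\in\mathbb H\setminus\mathbb R$ put $\tau=|x|/|\operatorname{Im}x|\ge1$. In $\mathbb R^4$,
$$\Delta\big(|x|^{-m}\sqrt\tau\big)=|x|^{-m-2}\sqrt\tau\,\Big((m-\tfrac12)(m-\tfrac32)-\tfrac14\tau^2\Big)\le C_m|x|^{-m-2}.$$
Fix $0<\kappa\le\frac12$ with $\kappa C_m\le m(m-2)$, and set
$$W(x)=|x|^{-m}(1-\kappa\sqrt\tau)+|x|^{-m'}.$$
Then
$$\Delta W\ge m'(m'-2)|x|^{-m'-2}. \tag{6}$$

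The set $\mathcal O=\{(x,y):|\operatorname{Im}x|<\kappa^2|x|/4\}$ is open, nonempty, symmetric and $\delta_t$-invariant. For $|x|\ge1$ we have $W\le2$. Moreover, for $|x|\ge1$ the inequality $W(x)>0$ forces $\kappa\sqrt\tau<2$, and so $(x,y)\notin\mathcal O$.

### 4.2. The obstruction

**Proposition 3.** *For every $C_0$ there is $\varepsilon_0>0$ such that no symmetric $\varphi\in C^\infty(M_a)$ satisfies*
$$G=g+\mathcal H\varphi>0,\qquad \operatorname{osc}\varphi\le C_0,\qquad \operatorname{Det}G\le\varepsilon_0\operatorname{Det}g\ \text{ outside }\mathcal O .$$

*Proof.* Suppose $\varphi$ is such a function. For $x\ne0$ put
$$\mathcal D(x,y)=U(x,y)-U(x,0).$$
This function is $\delta_\lambda$-invariant. Since $U$ is subharmonic and radial in each of $q_2,\dots,q_n$, we have $\mathcal D\ge0$. Also
$$\mathcal D(\delta_tq)\ge\Phi(q)-\log|x|-C_0\qquad(t>0). \tag{7}$$
Hence we can choose $R>0$, depending only on $C_0$ and the fixed exponents, so that $\mathcal D(\delta_tq)\ge2$ whenever $|x|=1$ and $|y|^\sigma\ge R/2$. Define
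$$b(x,y)=W(x)-R|y|^{-\sigma}\qquad(|x|\ge1,\ x\notin\mathbb R,\ y\ne0).$$
We claim that, if $\varepsilon_0$ is small,
$$\mathcal D(\delta_tq)\ge b(q)\quad\text{for all such $q$ and all }t>0. \tag{8}$$

Suppose instead that $b(q)-\mathcal D(\delta_tq)$ has a positive supremum. By periodicity we may restrict to $t\in[1,\lambda]$. Consider the set where this difference is at least a fixed positive number. There $b$ is bounded below by that number, so $|x|$, $\tau$ and $|y|^{-1}$ are bounded. Since $b\le2$, inequality (7) bounds $|y|$ as well.

The supremum is therefore attained at some $(q,t)$, where $b(q)>0$. The choice of $R$ excludes $|x|=1$, so the maximum is interior. Since $W(x)>0$, we have $\delta_tq\notin\mathcal O$.

*First derivatives.* The variation $(\delta_sq,t/s)$ leaves $\delta_tq$ fixed. So $b(\delta_sq)$ is stationary at $s=1$, which means
$$mW(x)+(m'-m)|x|^{-m'}=\sigma R|y|^{-\sigma-2}\sum_{j\ge2}a_j|q_j|^2 .$$
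As $W(x)>0$, this gives
$$|y|^{-\sigma}\ge\frac{m'-m}{\sigma a_nR}\,|x|^{-m'}. \tag{9}$$

*Second derivatives.* The function $(x,y)\mapsto U(tx,0)$ is $U$ composed with an $\mathbb H$-linear map, so $\mathcal H$ of it is nonnegative. At the maximum we therefore have
$$\delta_t^*G\ge\mathcal H(\mathcal D\circ\delta_t)\ge\mathcal Hb .$$
For a radial function $u(r)$ of $y$,
$$4\mathcal Hu(v,v)=\Big(u''-\frac{u'}r\Big)\sum_\xi dr(v\xi)^2+\frac{4u'}r|v|^2,\qquad \sum_\xi dr(v\xi)^2\le|v|^2 .$$
Thus $4\mathcal H(-|y|^{-\sigma})\ge\sigma(2-\sigma)|y|^{-\sigma-2}\,\mathrm{Id}$ on $\mathbb H^{n-1}$. So $\mathcal Hb$ is block diagonal and positive. By (6), (9) and (5),
$$\operatorname{Det}\mathcal Hb\ge c\,|x|^{-m'-2}|y|^{-(\sigma+2)(n-1)}\ge c'|x|^{-2|a|},$$
where $c'>0$ does not depend on $\varphi$ or $\varepsilon_0$.

On the other hand, $\delta_t^*g=g$ implies $\operatorname{Det}g\le Ce^{-2|a|\Phi}\le C|x|^{-2|a|}$. Since $\delta_tq\notin\mathcal O$,
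$$\operatorname{Det}(\delta_t^*G)(q)\le\varepsilon_0\operatorname{Det}g(q)\le C\varepsilon_0|x|^{-2|a|}.$$
This is a contradiction if $\varepsilon_0<c'/C$. So (8) holds.

Now apply (8) with $t=1/T$ at the point
$$q=\big(T\mathbf i,0,\dots,0,(4RT^m)^{1/\sigma}\big),\qquad T\to\infty.$$
Here $\tau=1$, so $b(q)\ge\frac14T^{-m}$. We obtain
$$\mathcal D(\mathbf i,0,\dots,0,r_T)\ge\tfrac14T^{-m},\qquad r_T=(4R)^{1/\sigma}\,T^{m/\sigma-a_n}\to0 .$$
But $\mathcal D(\mathbf i,\cdot)$ is smooth, even and zero at the origin. The left side is therefore $O(r_T^2)=O(T^{2m/\sigma-2a_n})$. This contradicts the second inequality in (5). ∎

### 4.3. Choice of the volume form

Fix a smooth symmetric function $\chi\not\equiv0$ on $M_a$ with $0\le\chi\le1$ and support in the image of $\mathcal O$. Suppose $(\varphi,A)$ solves (2) with $e^f=\chi+\varepsilon$, where $0<\varepsilon\le1$. By (K1), $\varphi$ is symmetric. We bound $A$ and $\operatorname{osc}\varphi$ independently of $\varepsilon$.

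The operator $\operatorname{tr}_g\mathcal H$ is elliptic and has no zeroth-order term. So there is a smooth positive probability measure $\nu$ with $\int\operatorname{tr}_g\mathcal Hu\,d\nu=0$ for all $u$. By the arithmetic–geometric mean inequality,
$$4n=\int\operatorname{tr}_gG\,d\nu\ge4nA^{1/n}\int\chi^{1/n}d\nu .$$
Hence $A\le A_0$.

By [Sr], the oscillation estimate needs only an upper bound for $Ae^f$. Since this uniformity is essential, we recall the proof in our case, following Błocki's method [B].

Normalize $\sup\varphi=0$. From $\operatorname{tr}_g\mathcal H\varphi\ge-4n$ and the Green function, $\|\varphi\|_{L^1}\le C$. Using some $\delta_t$, move a minimum point $p$ of $\varphi$ to the unit sphere. Fix $\eta>0$ with $\mathcal H(\eta|q-p|^2)\le g$ on $B_{1/2}(p)$, and put $u=\varphi+\eta|q-p|^2$.

Let $\Sigma\subset B_{1/2}(p)$ be the set of points where $u$ has a supporting affine function from below with slope less than $\eta/4$. Every such slope occurs, so $\int_\Sigma\det\nabla^2u\ge c$. On $\Sigma$ we have $\nabla^2u\ge0$, and Minkowski's determinant inequality gives
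$$\det\nabla^2u\le\det\mathcal Hu\le\det G\le C .$$
Thus $|\Sigma|\ge c$. Since $\varphi\le\varphi(p)+\eta$ on $\Sigma$, the $L^1$ bound gives $\operatorname{osc}\varphi\le C_0$.

Take $\varepsilon_0$ from Proposition 3, and choose $\varepsilon$ with $A_0\varepsilon\le\varepsilon_0$. Then (2) has no solution with $e^f=\chi+\varepsilon$. By Lemma 2, no constant multiple of $(\chi+\varepsilon)^2dV_g$ is the volume form of an HKT metric. This proves Theorem A. ∎

## 5. Proof of Theorem B

By (K3) it suffices to prove $G\le Cg$. Replacing $(\varphi,f)$ by $(\varphi\circ\delta_t,f\circ\delta_t)$ changes none of the constants. So any point under consideration may be moved to the unit sphere.

Put $\Psi=\log\det G$. By (2), $\Psi$ is bounded in $C^2$ on the shell $\frac12\le|q|\le\frac32$.

### 5.1. A supersolution

Put $\varepsilon_1=e^{-10C_0}$. For $0<\gamma\le2+\varepsilon_1$ let
$$w=e^{-\gamma\Phi}\psi,\qquad \psi=2-e^{-10\varphi}\in[1,2].$$
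Then
$$e^{\gamma\Phi}Lw=\psi\big(\gamma^2|d\Phi|_G^2-\gamma\mathcal T\big)+10e^{-10\varphi}\big(4n-\mathcal T-10|d\varphi|_G^2-2\gamma\langle d\Phi,d\varphi\rangle_G\big).$$
By (4), the first term is at most $3\varepsilon_1\mathcal T$. Also by (4), $2\gamma|\langle d\Phi,d\varphi\rangle_G|\le\frac12\mathcal T+9|d\varphi|_G^2$. So the second term is at most $40n-\varepsilon_1(5\mathcal T+10|d\varphi|^2_G)$. Therefore
$$Lw/w\le C-c\big(\mathcal T+|d\varphi|_G^2\big). \tag{10}$$

### 5.2. Doubling the variables

Fix $j$ and put $\ell=e_j\mathbb H$. Let $F(q,h)$ be a function of $q$ and $h\in\ell$, and let $B:\mathbb H^n\to\ell\subset\mathbb H^n$ be $\mathbb H$-linear. Define
$$L_BF(q,h)=\sum_{\alpha=1}^{4n}\frac{d^2}{dt^2}\Big|_{t=0}F(q+tE_\alpha,\;h+tBE_\alpha),$$
where $(E_\alpha)$ is any real $G_q$-orthonormal basis. At a local maximum of $F$ we have $L_BF\le0$ for every $B$.

Averaging over the bases $(E_\alpha\xi)$ lets us replace $\nabla^2U$ by $G$ in the next two computations. Differentiating the equation once gives
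$$L_B\big[dU_q(h)\big]=d\Psi(h)+2\operatorname{tr}B. \tag{11}$$
If $1+B$ is invertible, the inequality $x\ge1+\log x$ applied to eigenvalues gives
$$L_B[U(q+h)]=\operatorname{tr}_{G_q}\big((1+B)^*G_{q+h}\big)\ge4n+\Psi(q+h)-\Psi(q)+2\log|\det(1+B)| .$$
So the Taylor remainder $\mathcal R(q,h)=U(q+h)-U(q)-dU_q(h)$ satisfies
$$L_B\mathcal R\ge2\log|\det(1+B)|-2\operatorname{tr}B-C|h|^2 \tag{12}$$
for $\frac34\le|q|\le\frac54$ and $|h|\le\frac14$.

In Steps 1 and 2 we choose $B$ as follows. At a given point $(q,h)$ with $h\neq0$, let $\rho:\mathbb H^n\to\mathbb H$ be the $\mathbb H$-linear form with $\operatorname{Re}\rho=-\frac12d\log w$. Put $Bv=h\rho(v)$. Then
$$\operatorname{tr}B=4\operatorname{Re}\rho(h),\qquad\det(1+B)=|1+\rho(h)|^4. \tag{13}$$

For $s>0$ put $\beta=1+s/2$ and $Z=|h|^sw(q)^\beta$. The derivative of $\log Z$ in the direction $(v,Bv)$ is $d\log w(v)$. Moreover,
$$L_B\log|h|=\sum_\alpha\Big(|\rho(E_\alpha)|^2-2\big(\operatorname{Re}\rho(E_\alpha)\big)^2\Big)=\tfrac12|d\log w|_G^2 .$$
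Hence $L_B\log Z=\beta Lw/w-|d\log w|_G^2$, and so
$$L_BZ=\beta Z\,Lw/w. \tag{14}$$
If $\gamma=sa_j/\beta$, then $Z$ is invariant under $(q,h)\mapsto(\delta_\lambda q,\lambda^{a_j}h)$. The functions $dU_q(h)$ and $\mathcal R$ have the same invariance.

### 5.3. Step 1: the gradient

Take $s=1$ and $\gamma=2a_j/3$. The hypothesis gives $a_j\le3$, so $\gamma\le2$. Let $Q$ be the maximum of $dU_q(h)/Z$. We may assume that $Q\ge1$ and that it is attained where $|q|=|h|=1$. By (10), (11), (13) and (14), at that point
$$0\ge L_B\big[dU(h)-QZ\big]\ge d\Psi(h)-4\,d\log w(h)+QZ\big(c\mathcal T+c|d\varphi|_G^2-C\big).$$
Here $|d\log w(h)|\le C+C|dU(h)|\le CQ$. Thus $\mathcal T+|d\varphi|_G^2\le C$. By (3), $|d\varphi|_g\le C$ at this point, so $Q\le C$. Doing this for each $j$ gives
$$|dU|_g\le C\quad\text{on }M_a. \tag{15}$$

### 5.4. Step 2: the Taylor remainder

By the hypothesis we can choose $\theta_j\in(0,1)$, close to $\max(a_j-2,0)$, such that
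$$\Theta:=\sum_j\theta_j<1,\qquad \frac{2a_j}{2+\theta_j}\le2+\varepsilon_1 .$$
The margin $\varepsilon_1$ is what permits equality in the hypothesis. Put $s_j=2/(1+\theta_j)\in(1,2)$. We claim that
$$\mathcal R(q,h)\le C|h|^{s_j}\qquad\big(\tfrac34\le|q|\le\tfrac54,\ h\in e_j\mathbb H,\ |h|\le\tfrac14\big). \tag{16}$$

Take $s=s_j$, so that $\gamma=sa_j/\beta=2a_j/(2+\theta_j)$. Let $N=|dU|_g^2$. Let $\mathcal S=\sum_\alpha|d(\partial_\alpha U)|_G^2$, where $\partial_\alpha$ are the Euclidean partial derivatives. On the unit sphere, (15), (3) and $L\partial_\alpha U=\partial_\alpha\Psi$ give
$$LN\ge c\mathcal S-C\mathcal T,\qquad|dN|_G^2\le C(\mathcal S+\mathcal T),\qquad|d\log w|_G^2\le C\mathcal T .$$
Put $Y=Ze^{-\eta N}$. By (14),
$$\frac{L_BY}{Y}=\beta\frac{Lw}w-2\eta\langle d\log w,dN\rangle_G-\eta LN+\eta^2|dN|_G^2 .$$
The cross term is bounded by a small multiple of $\mathcal T$ plus $C\eta^2(\mathcal S+\mathcal T)$. So (10) gives, for a fixed small $\eta>0$,
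$$L_BY/Y\le C-c(\mathcal T+\mathcal S). \tag{17}$$

By (15), $|\rho(h)|\le C|h|$ on the unit sphere. Fix $r_0\le\frac14$ so that $|\rho(h)|\le\frac12$ for $|h|\le r_0$. For such $h$, (12) and (13) give $L_B\mathcal R\ge-C|h|^2$.

Let $Q$ be the supremum of $\mathcal R/Y$ over $0<|h|e^{-a_j\Phi(q)}\le r_0$. The ratio tends to $0$ as $h\to0$, because $U$ is smooth and $s<2$. On the outer boundary it is bounded, by (15). So we may assume that $Q\ge1$ and that $Q$ is attained at an interior point with $|q|=1$. There
$$0\ge L_B(\mathcal R-QY)\ge-C|h|^2+QY\big(c(\mathcal T+\mathcal S)-C\big).$$
Since $QY\ge c|h|^2$, we get $\mathcal T+\mathcal S\le C$. By (3), $|\nabla^2U(q)|\le C$, and hence $|dN(q)|\le C$.

Now differentiate $\mathcal R-QY$ along $t\mapsto(q-th,(1+t)h)$ at $t=0$. This gives
$$\nabla^2U_q(h,h)=QY\big(s+O(|h|)\big),$$
with a uniform constant in the error term. If $|h|$ is below a uniform threshold, then $QY\le C|h|^2$, so $Q\le C$. Otherwise $Q\le C$ by (15). This proves (16) for small $|h|$. The remaining range follows from (15).

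### 5.5. Step 3: the quaternionic Hessian

Put $\mu_k=G(e_k,e_k)$. The functions $e^{2a_k\Phi}\mu_k$ descend to $M_a$. It remains to bound
$$\Gamma=\max_k\max_{M_a}\big(e^{2a_k\Phi}\mu_k\big)^{1/\theta_k}.$$
Assume that $\Gamma$ is large and is attained for the index $j$ at a point $p$ with $|p|=1$. Put $\Lambda=\Gamma^{\theta_j}=\mu_j(p)$.

On the ball $|q-p|\le\frac14$ we have $\mu_k\le C_1\Gamma^{\theta_k}$ for all $k$. So the $n$ quaternionic eigenvalues of $G$ relative to $\sum_k\Gamma^{\theta_k}|dq_k|^2$ are bounded above. Their product is at least $c\Gamma^{-\Theta}$, so each of them is at least $c\Gamma^{-\Theta}$. Consequently, on this ball,
$$\mathcal T\le C\Gamma^\Theta. \tag{18}$$

Fix $\Theta<\Theta'<1$. Fix $r_1\le\frac14$ so that the error $C|h|^2$ in (12) is at most $1$ for $|h|\le r_1$. For $|q-p|\le\frac14$ and $h\in e_j\mathbb H$ with $|h|\le r_1$, consider
$$F(q,h)=\frac{\mu_j(q)}\Lambda-16(C_1+1)|q-p|^2+\Gamma^{\Theta'}\Big(\mathcal R(q,h)-\frac\Lambda8|h|^2\Big).$$
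By (16) and Young's inequality,
$$\mathcal R-\tfrac18\Lambda|h|^2\le C\Lambda^{-s_j/(2-s_j)}=C\Lambda^{-1/\theta_j}=C/\Gamma .$$
So for large $\Gamma$ the last term of $F$ is at most $\frac12$. We have $F(p,0)=1$, while $F<1$ where $|q-p|=\frac14$ or $|h|=r_1$. Hence $F$ has an interior maximum, and $\mu_j\ge\Lambda/2$ there.

At that point let $\pi$ be the $G_q$-orthogonal projection onto $e_j\mathbb H$, and take $B=-2\pi$. Then $1+B$ is a reflection and $\operatorname{tr}B=-8$. By (12) and a direct computation,
$$L_B\mathcal R\ge15,\qquad L_B|h|^2=2\sum_\alpha|BE_\alpha|^2=\frac{32}{\mu_j}\le\frac{64}\Lambda .$$
Concavity of $\log\det$ gives $L\mu_j\ge\mathcal H\Psi(e_j,e_j)\ge-C$. Also $L|q-p|^2\le C\mathcal T$. With (18), we obtain
$$0\ge L_BF\ge-C-C\Gamma^\Theta+7\Gamma^{\Theta'} .$$
Thus $\Gamma\le C$, and so $G\le Cg$. This proves Theorem B. ∎

The Corollary follows, because $1+(n-1)a>2n$ is equivalent to $(n-1)(a-2)>1$.

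## 6. Proof of Theorem C

Now $(M,g)$ is a general compact HKT manifold. For a tangent vector $v$, a sum over $E$ means the sum over $E=v,Iv,Jv,Kv$.

### 6.1. Two identities

The curvature $R$ of $\nabla$ commutes with $I,J,K$ and satisfies $R(IX,IY)=R(JX,JY)=R(X,Y)$ [So]. In particular, $R(Jv,IJv)=-R(v,Iv)$. The first Bianchi identity for $z,Iv,v$ gives
$$R(z,v)v+R(z,Iv)Iv=R(v,Iv)Iz .$$
Add this to the same identity with $Jv$ in place of $v$. We obtain
$$\sum_ER(z,E)E=0,\qquad\sum_ER(E,IE)=0. \tag{19}$$
The second identity also holds with $J$ or $K$ in place of $I$.

**Lemma 4.** *Let $G$ be an HKT metric, and let $E'$ run over $z,Iz,Jz,Kz$. Then*
$$(\nabla_zG)(v,v)=\sum_E(\nabla_EG)(E,z), \tag{20}$$
$$\sum_{E'}(\nabla^2_{E',E'}G)(v,v)=\sum_E(\nabla^2_{E,E}G)(z,z). \tag{21}$$

*Proof.* Write $G=\mathcal HU$ locally, and put $U_{X,Y,Z}=(\nabla_X\nabla^2U)(Y,Z)$. This is symmetric in $Y,Z$, and $U_{X,Y,Z}-U_{Y,X,Z}=-dU(R(X,Y)Z)$. The right side of (20) is
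$$\tfrac14\sum_E\big(U_{E,E,z}+U_{E,IE,Iz}+U_{E,JE,Jz}+U_{E,KE,Kz}\big).$$
The substitution $E\mapsto IE$ shows that $\sum_EU_{E,IE,Iz}=-\sum_EU_{IE,E,Iz}$. So this sum equals $-\frac12\sum_EdU(R(E,IE)Iz)$, which vanishes by (19). The $J$ and $K$ terms vanish in the same way. Finally, $\sum_EU_{E,E,z}=\sum_EU_{z,E,E}$ by (19). This proves (20).

Differentiating (20), we see that the two sides of (21) differ by
$$\sum_{E,E'}\big(\nabla^2_{E',E}G-\nabla^2_{E,E'}G\big)(E,E')=-\sum_{E,E'}\Big(G\big(R(E',E)E,E'\big)+G\big(E,R(E',E)E'\big)\Big).$$
This vanishes by (19). ∎

**Lemma 5.** *Let $G$ solve (2), and let $v\in T_pM$ satisfy $G(v,v)=1$. Extend $v$ by parallel transport along the $\nabla$-geodesics from $p$, and put $\mu=G(v,v)$. Then $L\sqrt\mu\ge-C|v|_g^2$ at $p$.*

*Proof.* At $p$ we have $d\mu=(\nabla G)(v,v)$ and $\nabla^2\mu(X,X)=(\nabla^2_{X,X}G)(v,v)$. Use (21), and differentiate the logarithm of (2) twice along geodesics. This gives
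$$L\mu=\tfrac14\sum_E\operatorname{tr}_G\nabla^2_{E,E}G\ge\tfrac14\sum_E|\nabla_EG|_G^2-C|v|_g^2 .$$
Let $z$ run over a real $G$-orthonormal basis of $(v\mathbb H)^\perp$. Each $\nabla_EG$ is hyperhermitian, so
$$\tfrac14|\nabla_EG|_G^2\ge d\mu(E)^2+2\sum_z(\nabla_EG)(E,z)^2 .$$
By (20) and Cauchy–Schwarz, $\sum_E(\nabla_EG)(E,z)^2\ge\frac14d\mu(z)^2$. Thus $L\mu\ge\frac12|d\mu|_G^2-C|v|_g^2$. Since $\mu(p)=1$, the lemma follows. ∎

### 6.2. Almost parallel metrics

**Lemma 6.** *Under the hypothesis of Theorem C, for every $\varepsilon>0$ there is a hyperhermitian metric $\hat g$ such that, for all $X$ and $v$,*
$$|(\nabla_X\hat g)(v,v)|\le\varepsilon|X|_g\,\hat g(v,v),\qquad|(\nabla^2_{X,X}\hat g)(v,v)|\le\varepsilon|X|_g^2\,\hat g(v,v).$$

*Proof.* Let $H$ be the group generated by the holonomy group at a point and the unit quaternions. These two groups commute, so all eigenvalues of elements of $H$ have modulus one. Take a composition series of the tangent space as a real $H$-module.

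On an irreducible quotient, $H$ spans a simple algebra. The trace form $\operatorname{tr}(xy)$ is nondegenerate on this algebra. Since $|\operatorname{tr}(xy)|\le4n$ for $x,y\in H$, the image of $H$ is bounded; this is Burnside's classical argument. So $H$ preserves an inner product on the quotient.

Parallel transport now gives parallel quaternionic subbundles $0=V_0\subset\dots\subset V_r=TM$, with parallel hyperhermitian metrics $g_k$ on $V_k/V_{k-1}$. Identify $TM$ with the sum of these quotients using $g$-orthogonal complements. Then $\nabla=\nabla^0+\mathcal N$, where $\nabla^0$ preserves each $g_k$ and $\mathcal N_XV_k\subset V_{k-1}$.

Put $\hat g=\sum_kt^{-2k}g_k$, so that $\nabla^0\hat g=0$. A fixed endomorphism that lowers the filtration has $\hat g$-norm $O(t)$ as $t\to0$. This applies to $\mathcal N_X$ and to its $\nabla^0$-derivative along the geodesic with velocity $X$, uniformly for $|X|_g=1$. If $v$ is parallel along that geodesic, the derivative of $\hat g(v,v)$ is $-2\hat g(\mathcal N_Xv,v)$. This formula and its derivative give both bounds for small $t$. ∎

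### 6.3. The estimate

Put $\psi=2-e^{-\varphi}\in[1,2]$. Then
$$L\psi\le4n-e^{-C_0}\big(\mathcal T+|d\varphi|_G^2\big).$$
Take $\hat g$ from Lemma 6, with $\varepsilon\le1$ to be chosen. Let $Q$ be the maximum of $|v|_G/(\psi|v|_{\hat g})$ over all nonzero tangent vectors. Suppose it is attained at $v\in T_pM$ with $|v|_G=1$. Extend $v$ as in Lemma 5, and put $Y=\psi|v|_{\hat g}$. At $p$,
$$\frac{LY}Y\le\frac{L\psi}\psi+C\varepsilon\big(\mathcal T+\sqrt{\mathcal T}\,|d\varphi|_G\big),$$
with $C$ independent of $\hat g$. Fix $\varepsilon$, depending only on $C_0$ and $n$, so that $LY/Y\le C-c\mathcal T$. This fixes $\hat g$.

Near $p$ we have $\sqrt\mu\le QY$, and both sides equal $1$ at $p$. Lemma 5 gives
$$c\mathcal T(p)\le C+C|v|_g^2\le C+CQ^{-2}.$$
If $Q\ge1$, then $\mathcal T(p)\le C$. By (3), $G\le Cg$ at $p$, and so $Q\le C$. Hence $G\le Cg$ everywhere, and (K3) gives solvability.

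### 6.4. Nilmanifolds

Suppose a nilmanifold with a left-invariant hypercomplex structure carries an HKT metric. By Barberis–Dotti–Verbitsky [BDV, Theorem 4.6], the structure is abelian: $[IX,IY]=[X,Y]$ on the Lie algebra, and likewise for $J$ and $K$. So the terms $\mathfrak z_k$ of the ascending central series are invariant under $I,J,K$.

The Obata connection is given by [So]
$$2\nabla_XY=[X,Y]+I[IX,Y]-J[X,JY]+K[IX,JY].$$
Hence $\nabla_X\mathfrak z_k\subset\mathfrak z_{k-1}$. The holonomy preserves the corresponding filtration of $TM$ and acts trivially on its quotients. It is therefore unipotent, and the first part of the theorem applies. This completes the proof of Theorem C. ∎
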